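\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\bb}{{\boldsymbol\beta}}
\newcommand{\GG}{{\boldsymbol\Gamma}}
\newcommand{\sfa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sfE}{\mathsf E}
\newcommand{\sft}{\mathsf t}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\CT}{CT}
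\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\eu}{e}
\DeclareMathOperator{\wt}{wt}

\title{Refined curve counting with theta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Block and G\"ottsche showed that the refined Severi degree $N^{d,\delta}(y)$ is a polynomial in $d$ once $d\ge\delta$. We remove the hypothesis on $d$. For all $d$ and $\delta$, we write $N^{d,\delta}(y)$ as a sum, over the partitions of $d$, of coefficients of products of universal power series. We determine these series from the theta functions of an explicit family of Schottky curves depending on $y$.

The partition $(1^d)$ gives the refined node polynomial. Every other partition gives an exponential times a polynomial, which first appears when $\delta$ reaches the codimension of a locus of nonreduced curves. With one more local factor, the formula extends to the tropical refined Severi degrees of all Hirzebruch surfaces and of the singular surfaces $\PP(1,1,m)$, again in the whole range.
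\end{abstract}

\maketitle

\section{Introduction}

The \emph{Severi degree} $N^{d,\delta}$ counts the reduced plane curves of degree $d$ with $\delta$ nodes that pass through $\frac{d(d+3)}2-\delta$ general points. It can be computed by the recursion of Caporaso and Harris \cite{CH}. For fixed $\delta$ it eventually agrees with a \emph{node polynomial} $N_\delta(d)$. This was shown for $d\ge2\delta$ by Fomin and Mikhalkin \cite{FM}, for $d\ge\delta$ by Block \cite{Bl}, and for $\delta\le 2d-2$ by Kleiman and Shende \cite{KS}. G\"ottsche \cite{Go} had predicted the last bound, together with a product formula for the generating function, which was proved by Tzeng \cite{Tz}; see also \cite{KST}.

G\"ottsche and Shende \cite{GS} deformed the recursion and obtained Laurent polynomials $N^{d,\delta}(y)$, the \emph{refined Severi degrees}. Their values at $y=1$ and $y=-1$ are the Severi degrees and the tropical Welschinger invariants. Block and G\"ottsche \cite{BG} identified them with counts of tropical curves, weighted by products of the quantum numbers
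\[
[k]=\frac{y^{k/2}-y^{-k/2}}{y^{1/2}-y^{-1/2}}.
\]
They deduced that $N^{d,\delta}(y)$ equals a \emph{refined node polynomial} $N_\delta(d;y)$ for $d\ge\delta$. They proved the analogous statement for the class $cF+dH$ on the Hirzebruch surface $\Sigma_m$ when $d\ge\delta$ and $c+m\ge2\delta$. The case $c=0$ is that of $\PP(1,1,m)$. G\"ottsche and Kikwai \cite{GK} showed that the generating functions of these polynomials are multiplicative; see also \cite{DN}.

In all these results $\delta$ is at most linear in $d$, whereas a plane curve can have $\binom d2$ nodes. From $\delta=2d-1$ on, nonreduced curves satisfy the point conditions, and the node polynomial is not expected to give the right answer; compare the second problem in \cite{Kl}. In this paper we give a formula of G\"ottsche's type for the refined Severi degrees which holds for all $d$ and $\delta$.

G\"ottsche's formula involves an elliptic curve. We replace it by curves of arbitrary genus $r$. Write the Jacobian of such a curve as $(\CC^*)^r$ modulo multiplicative periods $q_{kl}$. We require that the subgroup $z\mapsto(z,z^2,\dots,z^r)$ be tangent to the curve at $z=1$ and meet it again at $z=y$. These curves depend on the $r$ parameters $q_k=q_{kk}$. In Section~\ref{sec:series} we construct from their theta functions new coordinates $h_1,h_2,\dots$, and invertible power series
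\[
q_k/h_k,\quad q_{kl}\ (k<l),\quad B_k,\quad C,\quad D\quad\in\ \QQ(y)[[h_1,h_2,\dots]].
\]

Let $S$ be a smooth projective rational surface, and put $v(\beta)=\frac12\beta(\beta-K_S)$. A \emph{splitting} $\bb\vdash\beta$ is a sequence $(\beta_1,\beta_2,\dots)$ of effective classes, possibly zero, with $\sum k\beta_k=\beta$. Set
\begin{equation}\label{eq:U}
t=\sum_kkh_k,\qquad
U_\bb=C^{K_S^2}D\,\prod_kq_k^{-v(\beta_k)}B_k^{-K_S\beta_k}\prod_{k<l}q_{kl}^{-\beta_k\beta_l}.
\end{equation}
We write $\CT$ for the constant term with respect to the $h_k$.

\begin{theorem}\label{thm:main}
For all $d\ge1$ and $\delta,n\ge0$ with $\delta+n=\frac{d(d+3)}2$,
\[
N^{d,\delta}(y)=\sum_{d_1+2d_2+3d_3+\dots=d}\CT\ \frac{t^n\,C^9D\prod_kB_k^{3d_k}}{\prod_kq_k^{d_k(d_k+3)/2}\prod_{k<l}q_{kl}^{d_kd_l}}.
\]
More generally, on every smooth projective rational surface, the refined Gromov--Witten count of Section~\ref{sec:GW}, of curves of class $\beta$ through $n$ points, is
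\[
N_{\beta,n}=\sum_{\bb\vdash\beta}\CT\,t^nU_\bb .
\]
\end{theorem}

The formula shows what becomes of polynomiality when $\delta$ is large. For a finitely supported sequence $\mu=(d_2,d_3,\dots)$ of nonnegative integers, put
\[
\|\mu\|=\sum_{k\ge2}kd_k,\quad d_1=d-\|\mu\|,\quad v_k=\tfrac{d_k(d_k+3)}2,\quad
\codim_\mu(d)=\tfrac{d(d+3)}2-\sum_{k\ge1}v_k .
\]
The last number is the codimension of the locus of curves $\sum k\Gamma_k$ with $\deg\Gamma_k=d_k$. It is an affine function of $d$, of slope $\|\mu\|$. Further, let
\begin{equation}\label{eq:const}
\begin{gathered}
\alpha_k=\frac k{y^k-1},\qquad
c_{kl}=1-\frac{kl}{(\alpha_k-\alpha_l)(\alpha_{-k}-\alpha_{-l})},\\
b_k=\frac1k\prod_{j=1}^k\frac{y-1}{y^j-1}\prod_{j=1}^{k-1}\frac1{\alpha_j-\alpha_k}.
\end{gathered}
\end{equation}

\begin{theorem}\label{thm:walls}
There are polynomials $N_{\mu,i}(d;y)\in\QQ(y)[d]$, zero for $i<0$ and of degree $2i+2\sum_{k\ge2}v_k$ for $i\ge0$, such that for all $d\ge1$ and $0\le\delta\le\frac{d(d+3)}2$,
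\[
N^{d,\delta}(y)=\sum_{\|\mu\|\le d}\Big(\prod_{k\ge2}c_{1k}^{d_k}\Big)^{d}\,N_{\mu,\,\delta-\codim_\mu(d)}(d;y).
\]
The term $\mu=0$ is $N_\delta(d;y)$. At $\delta=\codim_\mu(d)$, the term $\mu$ equals
\[
\binom{v_1+v_2+\cdots}{v_1,v_2,\dots}\prod_{k\ge1}\big(k[k]\big)^{2v_k}\,b_k^{3d_k}\prod_{k<l}c_{kl}^{d_kd_l}.
\]
\end{theorem}

For $\delta\le2d-2$ only the term $\mu=0$ is present, in agreement with the threshold predicted in \cite{GS}. The first correction is the following.

\begin{corollary}\label{cor:first}
For $d\ge2$ and $n=\binom d2+1$,
\[
N^{d,2d-1}(y)-N_{2d-1}(d;y)=n(n-1)\,(y+2+y^{-1})^2\,(2y+5+2y^{-1})^{d-2}.
\]
\end{corollary}

On $\Sigma_m$, let $F$ be a fibre and let $E$, $H$ be disjoint sections with $E^2=-m$. The tropical refined Severi degrees of $\Sigma_m$ leave out the curves containing $E$. They are not deformation invariant, and Theorem~\ref{thm:main} does not apply to them directly. Nevertheless they are governed by the same series.

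\begin{theorem}\label{thm:hirz}
Fix $m\ge0$. There are power series $G_0=1,G_1,G_2,\dots$ in the $h_k$, whose coefficients are polynomial over $\QQ(y)$ in further variables $\iota_k$, with the following property. For $c\ge0$, $d\ge1$, $\beta=cF+dH$, and all $\delta,n\ge0$ with $\delta+n=v(\beta)$,
\[
N^{(\Sigma_m,\beta),\delta}(y)=\sum_{j\ge0}\ \sum_{\bb\vdash\beta-jE}\CT\ t^n\,U_\bb\,G_j\big|_{\iota_k=\beta_kE}.
\]
For $c=0$ this is the refined Severi degree of $(\PP(1,1,m),dH)$.
\end{theorem}

Each term is again an exponential times a polynomial in $c$ and $d$ (Proposition~\ref{prop:poly}). We also prove a version for relative Gromov--Witten invariants with arbitrary tangency conditions (Theorem~\ref{thm:rel}). For $m\le2$ the $G_j$ can be read off from Lemma~\ref{lem:cap}. For $m\ge3$ we prove their existence, but we have no closed formula for them. We do not treat general lattice polygons.

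The proofs pass through the threefold $S\times\CC$. Refined tropical counts are Gromov--Witten invariants by the work of Bousseau \cite{Bo}; see also \cite{ArB,DH}. They are therefore sheaf counts by \cite{MOOP}, a point also made in \cite{MR}. Severi degrees below the threshold were related to stable pairs in \cite{KT}. Our localization in Section~\ref{sec:loc} is a toric version of the reduction of nested Hilbert schemes to Carlsson--Okounkov classes \cite{GSY,GT}, and of the resulting universality \cite{La}. The idea of determining universal series by blow-up equations is taken from Nakajima and Yoshioka \cite{NY}. The main step here is an equivariant form of the Abramovich--Bertram formula \cite{AB} for a $(-2)$-curve. It says that the Fourier coefficients of the logarithm of a certain theta series are Darboux coordinates, and this forces the series to come from the curves described above. Section~\ref{sec:rel} follows the strategy of \cite{MP} for expressing relative invariants through absolute ones, with blow-ups in place of descendants.

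Section~\ref{sec:GW} collects what we need from Gromov--Witten theory, and Section~\ref{sec:series} defines the universal series. In Section~\ref{sec:loc} we obtain a formula of the required shape. In Section~\ref{sec:blowup} we derive equations for its ingredients, and in Section~\ref{sec:proofs} we solve them and prove Theorems~\ref{thm:main} and~\ref{thm:walls}. Section~\ref{sec:rel} treats relative invariants and proves Theorem~\ref{thm:hirz}.

\section{Refined Severi degrees and Gromov--Witten invariants}\label{sec:GW}

Throughout, $y=e^{\sqrt{-1}\,u}$, $c_\beta=-K_S\beta$, and
\[
f_k=k[k]^2=-f_{-k}.
\]

\subsection{Refined Gromov--Witten counts}
For $\beta\ne0$ and $n\ge0$, put $g_0=n+1-c_\beta$ and define $N^\circ_{\beta,n}$ by
\[
\sum_gu^{2g-2+c_\beta}\int_{[\overline M_{g,n}(S,\beta)]^\vir}(-1)^{g-g_0}\lambda_{g-g_0}\prod_{i=1}^n\mathrm{ev}_i^*(\mathrm{pt})
=\big(2\sin\tfrac u2\big)^{2g_0-2+c_\beta}N^\circ_{\beta,n}.
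\]
The disconnected counts $N_{\beta,n}$ are given by $\sum N_{\beta,n}Q^\beta z^n/n!=\exp\sum N^\circ_{\beta,n}Q^\beta z^n/n!$.

\begin{theorem}[\cite{Bo}]\label{thm:Bo}
Make the same definitions for $\PP^2$ relative to a line, or for $\Sigma_m$ relative to $E\cup H$, with unordered simple contacts at unspecified points. The result is the refined Severi degree of class $\beta$ with $\delta=v(\beta)-n$ nodes.
\end{theorem}

The statement in \cite{Bo} concerns connected curves and floor diagrams. It passes to reducible curves by the exponential formula of \cite[Section~4.4]{BG}.

Now let $S$ be smooth, projective and toric, with equivariant parameters $\eps=(\eps_1,\eps_2)$. Let $\CC^*$ act on $\CC$ with tangent weight $s$. Let $Z'_{GW}$ and $Z'_{DT}$ be the reduced equivariant Gromov--Witten and Donaldson--Thomas series of $S\times\CC$ in class $\beta$, with $n$ insertions of $\{p_0\}\times\CC$, where $p_0$ is a fixed point. Put
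\[
\cZ_{\beta,n}=\Big(\frac u{2\sin(u/2)}\Big)^{c_\beta}Z'_{GW}\quad\text{at}\quad s=\big(2\sin\tfrac u2\big)^{-2}=\frac{-y}{(1-y)^2},
\]
and $\cZ_n=\sum_\beta\cZ_{\beta,n}Q^\beta$. For a connected domain of genus $g$, the factor $\CC$ contributes $s^{-1}\sum_j(-1)^j\lambda_js^{g-j}$ to the integrand. So connected invariants are $s^{-1}$ times polynomials in $\eps$ and $s$. It also follows that $\cZ_{\beta,n}|_{\eps=0}=N_{\beta,n}$.

\begin{theorem}[{\cite[Theorem~1]{MOOP}}]
The series $Z'_{DT}$ is a rational function of the box counting variable $q$. For $q=-y$ we have $(-\sqrt{-1}\,u)^{c_\beta}Z'_{GW}=y^{-c_\beta/2}Z'_{DT}$.
\end{theorem}

Thus, at the above value of $s$,
\begin{equation}\label{eq:DT}
\cZ_{\beta,n}=(1-y)^{-c_\beta}Z'_{DT}\ \in\ \QQ(y)[\eps].
\end{equation}

\subsection{Degeneration along a toric curve}\label{sec:caps}
Let $E\subset S$ be a toric curve with $E^2=-m$ and $p_0\notin E$. Let $p\in E$ be a fixed point, with weight $\eps_1$ along $E$ and normal weight $\eps_2$. Let $\cP=\CC((u))[\eps][\sfa_k,\sfb_k:k\ge1]$. The variable $\sfa_k$ stands for a contact of order $k$ with $E$ carrying the class $[p]$, and $\sfb_k$ for one carrying the class $1$.

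Let $Y_{\beta,n}$ be the linear form on $\cP$ which sends a monomial to the corresponding disconnected invariant of $S\times\CC$ relative to $E\times\CC$, with labelled contacts, normalized like $\cZ_{\beta,n}$. Only monomials of total contact order $\beta E$ contribute. Put $Y_n=\sum_\beta Y_{\beta,n}Q^\beta$ and $x=Q^E$.

\begin{lemma}\label{lem:cap}
We have $\cZ_n=Y_n(e^{\sfb_1}P_m)$, where $P_m\in1+x\cP[[x]]$ depends only on $m$. Moreover $P_m=1$ for $m\le0$, and
\[
P_1=e^x,\qquad P_2=\exp\Big(x\sfb_1+(\eps_1+\eps_2)\sum_{j\ge1}\frac{x^j}{f_j}\Big).
\]
\end{lemma}

\begin{proof}
Degenerate $S$ to the normal cone of $E$. The new component is a ruled surface $\Sigma$, with fibre $F$ and disjoint sections $E$ and $H$, glued to $S$ along $H$. By the degeneration formula \cite{Li}, $\cZ_n=Y_n(\exp\mathcal C)$. Here $\mathcal C$ is the sum of the connected invariants of $(\Sigma\times\CC,H\times\CC)$ in the classes $aF+bE$, $a,b\ge0$. Each is multiplied by $x^b$, by its gluing and normalization factors, and by the dual contact conditions.

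With $\ell$ contacts, the virtual dimension is $a+(2-m)b+\ell$, and the insertions have degree at most $\ell$. Since $\Sigma$ is compact, $s$ times the invariant is a homogeneous polynomial in $\eps,s$ of degree at most
\[
1-a-(2-m)b.
\]
So there are finitely many terms for each $b$. For $b=0$ only the class $F$ with a point condition survives. It is the degree one cap of level $(0,0)$ of \cite{BP}, and it contributes $\sfb_1$. For $m\le0$ there is nothing else.

For $m=1$ the only other class is $E$. Its series is $(2su\sin\frac u2)^{-1}$ by \cite{BP}, which normalizes to $1$.

For $m=2$ we have $a\le1$. The series of the class $bE$ is that of $T^*\PP^1\times\CC$, namely $(\eps_1+\eps_2)/\big(sb(2\sin\frac{bu}2)^2\big)$, by \cite{Ma}. This equals $(\eps_1+\eps_2)/f_b$. The invariants with $a=1$ do not depend on $\eps$. So we may deform $(\Sigma,H)$ to $\PP^1\times\PP^1$ with its diagonal, as in \cite{AB}. Then $F+bE$ has bidegree $(1-b,b)$. Only $b=0,1$ contribute, and they contribute equally.
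\end{proof}

By the case $m\le0$ and Theorem~\ref{thm:Bo}, on $\PP^2$ we have $N_{dH,n}=N^{d,\delta}(y)$.

\begin{corollary}\label{cor:GW}
\leavevmode
\begin{enumerate}
\item Let $m=1$, and let $\pi:S\to\bar S$ contract $E$. The coefficient of $Q^{\pi^*\beta+jE}$ in $e^{-x}\cZ_0$ is $0$ for $j>0$, and is $\cZ_{\beta,0}(\bar S)$ for $j=0$.
\item Let $m=2$. Then $\exp\big(-(\eps_1+\eps_2)\sum_{j\ge1}x^j/f_j\big)\cZ_0$ is invariant under the reflection $\beta\mapsto\beta+(\beta E)E$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) The coefficient is $Y_{\pi^*\beta+jE,0}(e^{\sfb_1})$, and $(\pi^*\beta+jE)E=-j$. This gives the vanishing. Next degenerate $\bar S$ to $S\cup\PP^2$. For curves of degree $a\ge1$ in $\PP^2$, the degree bound above becomes $1-2a<0$. Hence $\cZ_{\beta,0}(\bar S)=Y_{\pi^*\beta,0}(1)$.

(2) The series is a linear combination of the $Q^\beta(1+x)^{\beta E}$ with $\beta E\ge0$. Each of these is invariant.
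\end{proof}

\section{The universal series}\label{sec:series}

A power series in countably many variables is an arbitrary formal sum of monomials. Equivalently, it is a compatible system of series in finitely many of the variables, the others being set to zero. Polynomials in the $\iota_k$ are understood as compatible systems too. Let $\Lambda$ be the group of finitely supported integer sequences $\nu=(\nu_1,\nu_2,\dots)$, and put $\|\nu\|=\sum k\nu_k$.

\subsection{A family of Schottky curves}
Fix $r$, and for the moment let $y$ be a transcendental number with $|y|=1$. Let $\mathcal G$ be a Schottky group with generators $\gamma_1,\dots,\gamma_r$, where $\gamma_k$ has repelling fixed point $\rho_k$, attracting fixed point $\rho_{-k}$, and a small multiplier $t_k$. The products
\[
x_k(p)=\prod_{\gamma\in\mathcal G/\langle\gamma_k\rangle}\frac{p-\gamma\rho_{-k}}{p-\gamma\rho_k}
\]
are the exponentials of the normalized abelian integrals of the quotient curve, with base point $\infty$. They satisfy $x_k(\gamma_lp)=q_{kl}x_k(p)$, where $(q_{kl})$ is the symmetric multiplicative period matrix; see \cite[Chapter~5]{BBEIM}. The functions $x_k$, $q_{kl}$ and $q_{kk}/t_k$ are holomorphic near $t_1=\dots=t_r=0$. At that point $x_k=(p-\rho_{-k})/(p-\rho_k)$ and $q_{kk}/t_k=1$, and $q_{kl}=x_k(\rho_{-l})/x_k(\rho_l)$ for $k\ne l$.

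We impose the conditions
\begin{equation}\label{eq:curve}
x_k(0)=y^k,\qquad x_k(p)=1-\frac kp+O(p^{-2})\quad\text{as }p\to\infty .
\end{equation}
For vanishing multipliers they read $\rho_{-k}=y^k\rho_k=\rho_k+k$. This has the nondegenerate solution $\rho_{\pm k}=\alpha_{\pm k}$. By the implicit function theorem, the curves satisfying \eqref{eq:curve} form a family with coordinates $q_k=q_{kk}$. For $k\ne l$, the $q_{kl}$ are convergent power series in $q_1,\dots,q_r$, compatible as $r$ grows. Their constant terms are $q_{kl}(0)=c_{kl}^{-1}$.

\subsection{The theta function}
For any system of invertible power series $q_{kl}$ ($k<l$) in the $q_k$, define
\begin{equation}\label{eq:theta}
\theta(w)=\sum_{\nu\in\Lambda}\ \prod_kq_k^{\binom{\nu_k}2}w_k^{\nu_k}\prod_{k<l}q_{kl}^{\nu_k\nu_l}.
\end{equation}
This is a power series, with constant term $1$, in $\xi_k=w_k$ and $\xi_{-k}=q_k/w_k$. Put $\vartheta_k=w_k\,\partial/\partial w_k$, and write
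\[
\log\theta(zw_1,z^2w_2,\dots)=\sum_{j\in\ZZ}\ell_j(w)z^j .
\]

\begin{proposition}\label{prop:iso}
Over any field containing $\QQ(y)$, exactly one system of invertible series $q_{kl}$ satisfies
\begin{equation}\label{eq:iso}
\sum_{j\ne0}f_j\,(\vartheta_a\ell_{-j})(\vartheta_b\ell_j)=0\qquad\text{for all }a,b\ge1 .
\end{equation}
It is the system of periods of the curves \eqref{eq:curve}. Its coefficients lie in $\QQ(y)$ and are regular at $y=1$.
\end{proposition}

\begin{proof}
We may set $\xi_{\pm k}=0$ for $k>r$.

\emph{Uniqueness.} If we treat the $q_{kl}$ as constants, then up to cubic terms
\[
\log\theta=\sum_a\xi_a+\sum_{|a|<|b|}\big(q_{|a||b|}^{\operatorname{sgn}(ab)}-1\big)\xi_a\xi_b-\frac12\sum_{k>0}(\xi_k+\xi_{-k})^2+\cdots .
\]
Let $k<l$ and $i=l-k$. In \eqref{eq:iso} for $(a,b)=(i,l)$, collect the terms of the form $\xi_i\xi_k\xi_{-l}$ times a monomial in $q_1,\dots,q_r$. We obtain
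\begin{equation}\label{eq:rec}
f_i\,(q_{kl}^{-1}-1)=f_l\,(1-q'_{ik})+\mathcal E_{kl}.
\end{equation}
Here $q'_{ik}=q_{ik}$ for $i\ne k$, and $q'_{kk}=0$. The term $\mathcal E_{kl}$ is a power series in $q_1,\dots,q_r$ without constant term, whose coefficients are Laurent polynomials over $\QQ[y^{\pm1}]$ in the $q_{ab}$, $a<b$. As $i,k<l$, equation \eqref{eq:rec} determines all coefficients, by induction on the degree and then on $l$. It also shows that they lie in $\QQ(y)$.

\emph{Existence.} For the curves \eqref{eq:curve}, $\theta$ is a translate of the Riemann theta function. Products of vectors are taken componentwise. For a point $P$ let $\partial_P=\sum_k(\log x_k)'(P)\vartheta_k$, in some local coordinate. We use the degenerate trisecant identity \cite[Proposition~2.10]{Fa}. For distinct points $a,b,P$ of the curve, there are constants $c\ne0$ and $c'$, independent of $w$, with
\[
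\partial_P\log\frac{\theta\big(w\,x(b)/x(a)\big)}{\theta(w)}
=c'+c\,\frac{\theta\big(w\,x(P)/x(a)\big)\,\theta\big(w\,x(b)/x(P)\big)}{\theta(w)\,\theta\big(w\,x(b)/x(a)\big)} .
\]
By \eqref{eq:curve}, $\partial_\infty$ is a nonzero multiple of $\partial=\sum k\vartheta_k$. Let $\sigma$ be the substitution $w\mapsto w\,x(0)$, that is, $w_k\mapsto y^kw_k$. Put
\[
\phi=\log\frac{\sigma\theta}{\theta},\qquad
\psi=\frac{\theta(w\,x(P))}{\theta(w)},\qquad
\psi^*=\sigma\Big(\frac{\theta(w/x(P))}{\theta(w)}\Big).
\]
The identity for the triple $(\infty,0,P)$ says that $\partial_P\phi=c'+c\,\psi\psi^*$. The identity for the triple $(P,0,\infty)$, taken at $w$ and at $w\,x(P)$, gives constants $c_0,c_1$ with
\begin{equation}\label{eq:lax}
\big(\partial+(\partial\phi)-c_0-c_1\sigma^{-1}\big)\psi^*=0,\qquad
\big(-\partial+(\partial\phi)-c_0-c_1\sigma\big)\psi=0 .
\end{equation}

Take all $\xi_{\pm k}$ small, so that $\theta$ is close to $1$. Let $\oint$ be the average over the circle $(zw_1,\dots,z^rw_r)$, $|z|=1$. The two operators in \eqref{eq:lax} are transposes of each other with respect to $\oint$. Apply $\vartheta_b$ to the first equation, multiply by $\psi$, and average. This gives $\oint\psi\psi^*\,\partial\vartheta_b\phi=0$, and hence $\oint(\partial_P\phi)(\partial\vartheta_b\phi)=0$. As $P$ varies, the $\partial_P$ span the same space as the $\vartheta_a$. So $\oint(\vartheta_a\phi)(\partial\vartheta_b\phi)=0$. Since $\phi=\sum_j(y^j-1)\ell_j$, this is \eqref{eq:iso}.

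Finally, at $y=1$ we have $f_i=i^3$ and $c_{kl}=\big(\frac{k+l}{k-l}\big)^2$. So \eqref{eq:rec} produces no poles there.
\end{proof}

The linear equations \eqref{eq:lax} are those attached to a tangent trisecant in \cite{Kr}. They are the Lax equations of the intermediate long wave equation, whose connection with Hilbert schemes of points is known \cite{BSTV}.

From now on $y$ is a variable. Define $h_k$ by
\begin{equation}\label{eq:h}
h_k=\text{the part of }\ \sum_{j>0}f_j\,\ell_{-j}\,\vartheta_k\ell_j\ \text{ which is independent of }w .
\end{equation}
Every monomial of $\vartheta_k\ell_j$ contains $\xi_k$ or $\xi_{-k}$. Hence $h_k=q_k(f_k+\cdots)$, and we may take the $h_k$ as coordinates.

\subsection{The series $B_k$, $C$ and $D$}
For a series $\varphi(w)$, write $\varphi\langle z\rangle=\varphi(B_1z,B_2z^2,\dots)$.

\begin{definition}\label{def:BCD}
The invertible series $B_k$, $C$, $D$ are defined by $D(0)=1$ and the following two conditions.
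\begin{enumerate}
\item The series $e^{-z}\theta\langle z\rangle-C$ contains only negative powers of $z$.
\item The series $e^{-z}\theta^\sharp\langle z\rangle$ contains no positive power of $z$, where
\[
\theta^\sharp=\sum_{j,k,l\ge1}\frac{\partial\log q_{kl}}{\partial h_j}\,\vartheta_j\vartheta_k\vartheta_l\theta
+\sum_k\frac{\partial\log(C^6D/h_k)}{\partial h_k}\,\vartheta_k\theta .
\]
\end{enumerate}
\end{definition}

The first sum includes $k=l$. The apparent poles of $\theta^\sharp$ are $(\nu_k^3-\nu_k)/h_k$ in the term $\nu$, and they are cancelled by $q_k^{\binom{\nu_k}2}$. In $\theta\langle z\rangle$ and $\theta^\sharp\langle z\rangle$, the coefficient of each monomial in $h$ has only finitely many negative powers of $z$. So both conditions make sense. That they can be satisfied is shown in Section~\ref{sec:proofs}.

\begin{lemma}\label{lem:BCD}
Over any field containing $\QQ(y)$, these conditions have at most one solution. Its coefficients lie in $\QQ(y)$ and are regular at $y=1$. Moreover $B_k(0)=b_k$ and $C(0)=1$.
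\end{lemma}

\begin{proof}
At $h=0$ only the $\nu$ with all $\nu_k\in\{0,1\}$ contribute to $\theta$. Condition (1) then says that $C(0)=1$ and $\theta\langle z\rangle=e^z$. This determines the $B_k(0)$ successively.

To compute them, let the $q_k$ tend to $0$ in \eqref{eq:lax}, with $P$ the point with coordinate $p$. Then $x_k(p)=1+k/(\alpha_k-p)$. The three functions $\partial\psi-\psi\,\partial\phi$, $\psi$ and $\sigma\psi$ remain linearly dependent. Comparing their constant terms and their coefficients of $w_1$, we find
\[
\partial\psi-\psi\,\partial\phi=p\,(\sigma\psi-\psi).
\]
Substitute $w_k=B_k(0)z^k$, and work modulo $z^{r+1}$. Then $\phi=(y-1)z$. So the coefficients of $\psi=\sum\psi_kz^k$ satisfy $\psi_0=1$ and
\[
(y^k-1)(\alpha_k-p)\,\psi_k=(y-1)\,\psi_{k-1}.
\]
By the definition of $\psi$, the polar part of $\psi_k$ at $p=\alpha_k$ is $kB_k(0)/(\alpha_k-p)$. Hence $B_k(0)=b_k$. Its value at $y=1$ is $2^{k-1}/k!^2\ne0$.

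At $h=0$ we have $e^{-z}(\vartheta_k\theta)\langle z\rangle=b_kz^k+O(z^{k+1})$. Let $h^a\ne1$ be a monomial and let $k\ge1$. The coefficient of $h^az^k$ in (1) therefore expresses the coefficient of $h^a$ in $B_k$ through those in $B_1,\dots,B_{k-1}$ and through coefficients of proper divisors of $h^a$. This determines the $B_k$, and then $C$. In the same way (2) determines the $\partial\log D/\partial h_k$. These steps introduce no poles at $y=1$.
\end{proof}

\begin{example}
Set $q_2=q_3=\dots=0$. The Jacobi triple product gives
\[
h_1=\sum_{j\ge1}\frac{[j]^2q_1^j}{(1-q_1^j)^2}=q_1+(y+4+y^{-1})q_1^2+\cdots .
\]
This is the series $\widetilde{DG}_2(y,q_1)$ of \cite{GS}. To first order, Definition~\ref{def:BCD} gives
\[
B_1=1-(y+3+y^{-1})q_1,\qquad C=1-q_1,\qquad D=1+(y+10+y^{-1})q_1 .
\]
Theorem~\ref{thm:main} then gives $N_1(d;y)=\binom{d-1}2(y+y^{-1})+2d^2-3d+1$, as in \cite{BG}.
\end{example}

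\section{Localization}\label{sec:loc}

Let $S$ be smooth, projective and toric, and let $\KK=\QQ((y))$. A \emph{toric splitting} of $\beta$ is a sequence $\GG=(\Gamma_k)$ of invariant effective divisors whose classes form a splitting $\bb\vdash\beta$. For a fixed point $p$, let $\eps^p=(\eps_1^p,\eps_2^p)$ be the tangent weights, and let $h^p=(h^p_k)$ be the sequence of weights of the $\cO(\Gamma_k)$ at $p$. Thus $h^p$ records the multiplicities of the $\Gamma_k$ along the two toric curves through $p$. We write $\eu$ for the equivariant Euler class.

\begin{proposition}\label{prop:loc}
There are constants $\kappa_k,\kappa_{kl},\kappa'_k\in\KK^*$ and a series $\Phi(h;\eps)\in\KK[[h,\eps]]$, all independent of $S$, such that
\[
\cZ_{\beta,n}=\sum_\GG t(h^{p_0})^n\wt(\GG),
\]
where the sum runs over the toric splittings of $\beta$ and
\begin{gather*}
\wt(\GG)=\kappa(\bb)\prod_k\eu\big(-\chi(\cO_{\Gamma_k}(\Gamma_k))\big)\ \exp\sum_p\frac{\Phi(h^p;\eps^p)}{\eps_1^p\eps_2^p},\\
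\kappa(\bb)=\prod_k\kappa_k^{v(\beta_k)}(\kappa_k')^{-K_S\beta_k}\prod_{k<l}\kappa_{kl}^{\beta_k\beta_l}.
\end{gather*}
The series $\Phi$ is symmetric in $\eps_1,\eps_2$ and has only terms of total degree at least $3$.
\end{proposition}

\begin{proof}
We use \eqref{eq:DT}. By \cite{MNOP}, the fixed ideal sheaves $\mathcal I$ on $S\times\CC$ are isolated. Each contributes $(-y)^{\chi(\cO/\mathcal I)}\eu(-T^\vir)$, where $T^\vir=\chi(\cO,\cO)-\chi(\mathcal I,\mathcal I)$.

\emph{Step 1: slicing.} Let $\sft$ be the character of the coordinate function on $\CC$. Then $\mathcal I=\bigoplus_{i\ge0}I_i\sft^i$, where $I_0\subset I_1\subset\cdots$ are invariant ideals on $S$, almost all equal to $\cO$. Write $I_i=J_i\otimes M_i^{-1}$, where $J_i$ has finite colength $n_i$ and $M_i=\cO(\sum_{k>i}\Gamma_k)$. Then $\GG$ is a toric splitting of $\beta$. Each insertion contributes the weight $t(h^{p_0})$ of $\sum k\Gamma_k$ at $p_0$; see \cite[Section~2.4]{MOOP}. With $I_{-1}=0$,
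\[
\chi(\mathcal I,\mathcal I)=\sum_{i,j\ge0}\chi(I_i-I_{i-1},I_j)\,\sft^{j-i}.
\]
So $T^\vir=T_0+V$, where $T_0$ is the value for $J_i=\cO$, and
\[
V=\sum_{i,j\ge0}(\sfE_{i,j}-\sfE_{i-1,j})\,\sft^{j-i},\qquad
\sfE_{i,j}=\chi(M_i^{-1},M_j^{-1})-\chi(I_i,I_j),\qquad\sfE_{-1,j}=0 .
\]
The class $\sfE_{i,j}$ is a sum of contributions of the toric charts. By \cite{CO}, each of these is an honest representation, and the total rank is $n_i+n_j$. The class $V$ is a Laurent polynomial in $\sft$ of rank $0$. Its $\sft^0$-part is $\sum_i\sfE_{i,i}-\sum_{k\ge1}\sfE_{k-1,k}$, and $\sfE_{i,i}$ is the tangent space of $S^{[n_i]}$ at $J_i$.

Suppose that $I_{k-1}\not\subset I_k$ on some chart. There $\operatorname{Hom}(I_{k-1},I_k)$ has no invariants and $\operatorname{Ext}^2(I_{k-1},I_k)=0$, while $\cO(\Gamma_k)$ has an invariant section. So $\sfE_{k-1,k}$ contains the trivial character, and $\eu(-V)=0$. We may therefore sum over all sequences of invariant ideals $J_i$, with no nesting condition.

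This sum factors as $\prod_pW(h^p;\eps^p)$. Here $W(h;\eps)=\sum(-y)^{\sum n_i}\eu(-V)$ is the same sum on $\CC^2$, with $\cO(\Gamma_k)$ replaced by a trivial bundle of indeterminate weight $h_k$. If $h_k=0$ for $k>r$, only sequences with $J_r\subset J_{r+1}\subset\cdots$ contribute. So each power of $y$ has finitely many terms. Passing to the reduced series divides by $\prod_pW(0;\eps^p)$.

\emph{Step 2: poles.} The coefficients of $W$ are homogeneous of degree $0$ in $(h,\eps,s)$. Put $s=1$ in this step, and expand the factors involving $s$. We claim that each $y$-coefficient of $\eps_1\eps_2\log\big(W(h;\eps)/W(0;\eps)\big)$ is a power series in $h$ and $\eps$.

Let $e_k\in\Lambda$ be the $k$-th basis vector. By localization, each coefficient of
\[
W(h+\eps_1e_k;\eps_1,\eps_2)\,W(h;-\eps_1,\eps_2)
\]
is a sum of equivariant integrals over products of Hilbert schemes of points of $\PP^1\times\CC$. The $k$-th line bundle has degree one on $\PP^1$. The integrand is $\prod_lc_{n_{l-1}+n_l}(\sfE_{l-1,l})$ times the inverse Euler class of the part of $V$ involving $\sft$. These Hilbert schemes are proper over symmetric powers of $\CC$. Hence the integrals lie in $\QQ[[h,\eps]][\eps_2^{-1}]$.

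The same holds with $e_k$ replaced by $0$. Taking the logarithm of the quotient, we see that $\log W(h+\eps_1e_k)-\log W(h)$ has its coefficients in this ring. Let $\partial_k=\partial/\partial h_k$ and apply the operator $\eps_1\partial_k/(e^{\eps_1\partial_k}-1)$. It follows that $\eps_1\partial_k\log W$ has poles only along $\eps_2=0$. By symmetry, $\eps_1\eps_2\partial_k\log W$ has no poles. This proves the claim.

\emph{Step 3: the class $T_0$.} We have
\[
T_0=\sum_k\chi(\cO_{\Gamma_k}(\Gamma_k))+\sum_{a\ne0}\chi(A_a)\,\sft^{-a}.
\]
Each $A_a$ is a universal integral combination of classes $L-\cO$, where $L$ is a Laurent monomial in the $\cO(\Gamma_k)$. For $A=\chi(A_a)$,
\[
\eu(-A\sft^{-a})=(as)^{-\operatorname{rk}A}\exp\sum_{j\ge1}(j-1)!\,\frac{\operatorname{ch}_j(A)}{(-as)^j}.
\]
By equivariant Riemann--Roch, the exponent is a sum over the fixed points of the form required for $\Phi$.

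The rank of $\chi(L-\cO)$ is $v(L)$, and $\chi(\cO/\mathcal I)=\sum_i\big(n_i-v(M_i^{-1})\big)$. Each $v(L)$ is a universal integral combination of the $v(\beta_k)$, $K_S\beta_k$ and $\beta_k\beta_l$ ($k<l$). So the powers of $as$, the remaining power of $-y$, and $(1-y)^{-c_\beta}$ can be absorbed into $\kappa(\bb)$.

Finally, consider the series of Step~2, divided by $\eps_1^p\eps_2^p$ and summed over $p$. Its terms of degree at most $1$ give $0$, as $S$ is compact. Its terms of degree $2$ give a combination of the same intersection numbers, with coefficients in $y\QQ[[y]]$. They too are absorbed into $\kappa(\bb)$. The other terms go into $\Phi$, with $s=-y/(1-y)^2$ restored degree by degree.
\end{proof}

Expand in $\eps$:
\[
\Phi=\Phi_0+(\eps_1+\eps_2)\Phi_1+(\eps_1+\eps_2)^2\Phi_2+\eps_1\eps_2\Phi_3+O(\eps^3).
\]
Until Theorem~\ref{thm:main} is proved, the letters $q_k,q_{kl},B_k,C,D$ denote the following series over $\KK$:
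\begin{equation}\label{eq:DTseries}
\begin{gathered}
q_k=h_k\kappa_k^{-1}e^{-\partial_k^2\Phi_0},\qquad
q_{kl}=\kappa_{kl}^{-1}e^{-\partial_k\partial_l\Phi_0},\qquad
B_k=\kappa_k'e^{\partial_k\Phi_1-\frac12\partial_k^2\Phi_0},\\
C=e^{\Phi_2-\Phi_3},\qquad D=e^{12\Phi_3}.
\end{gathered}
\end{equation}
We form $U_\bb$, $\theta$ and $\theta^\sharp$ from them.

Fix a fixed point $p$ and a toric curve $E$. For a series $G(h,\iota;\eps)$, let $\cZ_{\beta,n}[G]$ be the sum in Proposition~\ref{prop:loc} with the extra factor $G$, evaluated at $h=h^p$ and $\iota_k=\beta_kE$.

\begin{proposition}\label{prop:limit}
The sum $\cZ_{\beta,n}[G]$ is a power series in $\eps$. Its value at $\eps=0$ is
\[
\sum_{\bb\vdash\beta}\CT\,t^n\,U_\bb\,G\big|_{\iota_k=\beta_kE,\ \eps=0}.
\]
\end{proposition}

\begin{proof}
Fix $\bb$, and let $L_k$ be a linearized line bundle of class $\beta_k$. The $\Gamma_k$ are the fixed points of $|L_k|$. The universal divisor has class $L_k\boxtimes\cO(1)$. As $H^2(L_k)=0$, we have $\chi(\cO_{\Gamma_k}(\Gamma_k))=T|L_k|-H^1(L_k)\otimes\cO(1)$.

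So the sum over $\GG$ is the localization of an equivariant integral over $\prod_k|L_k|$. Its integrand contains $\prod_k\eu(H^1(L_k)\otimes\cO(1))$. At $\eps=0$, write $h_k$ for the hyperplane classes. As $\dim|L_k|-\dim H^1(L_k)=v(\beta_k)$, the integral extracts the coefficient of $\prod h_k^{v(\beta_k)}$ from the other factors. The exponent in $\wt(\GG)$ becomes
\[
\frac12\sum_{k,l}\beta_k\beta_l\,\partial_k\partial_l\Phi_0-\sum_kK_S\beta_k\,\partial_k\Phi_1+K_S^2\Phi_2+c_2(S)\Phi_3 .
\]
Now use $\beta_k^2=2v(\beta_k)+K_S\beta_k$ and $c_2(S)=12-K_S^2$.
\end{proof}

\section{Blow-up equations}\label{sec:blowup}

\subsection{The blow-up factor}
Let $\pi$ be the blow-up of a fixed point $p$ with weights $(\eps_1,\eps_2)$, and let $E_1$ be the exceptional curve. Every toric splitting on the blow-up is uniquely of the form $\pi^*\GG+\nu E_1$ with $\nu\in\Lambda$. Its weight is $\wt(\GG)R_\nu(h^p;\eps)$, where
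\begin{multline*}
R_\nu(h;\eps)=\kappa(\nu E_1)\prod_k\Pi_{\nu_k}(h_k)\\
\times\exp\Big(\frac{\Phi(h+\eps_1\nu;\eps_1,\eps_2-\eps_1)}{\eps_1(\eps_2-\eps_1)}
+\frac{\Phi(h+\eps_2\nu;\eps_1-\eps_2,\eps_2)}{\eps_2(\eps_1-\eps_2)}-\frac{\Phi(h;\eps)}{\eps_1\eps_2}\Big).
\end{multline*}
The factor $\Pi_a$ is read off from $R\pi_*\cO(aE_1)$:
\[
\Pi_a(h)=\prod_{\substack{i,j\ge1\\ i+j\le a}}(h+i\eps_1+j\eps_2)\quad(a\ge0),\qquad
\Pi_a(h)=\prod_{\substack{i,j\ge0\\ i+j<-a}}(h-i\eps_1-j\eps_2)\quad(a<0).
\]
If $\pi^*\Gamma_k+aE_1$ is not effective, then $\Pi_a(h_k^p)=0$. So we may sum over all $\nu\in\Lambda$.

The poles in the exponent cancel, so $R_\nu$ is a power series. Its order is $\sum_k\binom{\nu_k}2$, and it is divisible by $h_k$ if $\nu_k<0$. Hence, with finitely many nonzero $h_k$, the sum of the $R_\nu$ with given $\|\nu\|$ converges, and it tends to $0$ as $\|\nu\|\to-\infty$. This justifies the infinite sums below.

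\begin{lemma}\label{lem:R}
There is a series $\varrho(h)$ such that
\[
\sum_\nu R_\nu\,\zeta^\nu=C^{-1}\Big(\theta+\frac{\eps_1+\eps_2}6\,(\theta^\sharp+\varrho\,\theta)\Big)\Big|_{w_k=B_k\zeta_k}+O(\eps^2).
\]
\end{lemma}

\begin{proof}
Write $\partial_\nu=\sum\nu_k\partial_k$. By Taylor expansion, the exponent in $R_\nu$ is
\[
-\tfrac12\partial_\nu^2\Phi_0+\partial_\nu\Phi_1-\Phi_2+\Phi_3
+(\eps_1+\eps_2)\Big(-\tfrac16\partial_\nu^3\Phi_0+\partial_\nu(\Phi_2+\Phi_3)+\tfrac16\varrho\Big)+O(\eps^2),
\]
with $\varrho$ independent of $\nu$. Also
\[
\Pi_a(h)=h^{\binom a2}\Big(1+(\eps_1+\eps_2)\frac{a^3-a}{6h}\Big)+O(\eps^2).
\]
Now compare with \eqref{eq:DTseries}, noting that $6(\Phi_2+\Phi_3)=\log(C^6D)$.
\end{proof}

\subsection{Separating the splittings}
Corollary~\ref{cor:GW} concerns sums over all toric splittings. Further blow-ups allow us to take these sums apart.

\begin{lemma}\label{lem:sep}
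Let $p$ be a fixed point not on $E$. Both parts of Corollary~\ref{cor:GW} remain true if all sums are restricted to the toric splittings with a prescribed value of $h^p$.
\end{lemma}

\begin{proof}
Blow up $p$, then a fixed point of the exceptional curve, and so on, $N$ times in all. Let $E_1,\dots,E_N$ be the total transforms of the exceptional curves. The invariant of the new surface in class $\beta-\sum j_iE_i$ is $\cZ_{\beta,0}[G_{\mathbf j}]$, for a series $G_{\mathbf j}\in\KK[[h,\eps]]$ independent of $\beta$. It satisfies
\[
G_{\mathbf j}|_{\eps=0}=\prod_i\tau_{j_i},\qquad\text{where }\tau_j=\sum_{\|\nu\|=-j}R_\nu(h;0).
\]
Corollary~\ref{cor:GW} applies to $E$ on the new surface. So it holds for the numbers $\cZ_{\beta,0}[G_{\mathbf j}]$.

Give $h_k$ weight $k$. For $j\ge1$, all terms of $\tau_j$ have weight at least $j$. The monomial $h_j$ arises only from $\nu=-e_j$, so its coefficient is nonzero. Hence the products of the $\tau_j$ span $\KK[[h]]$ modulo terms of any given weight.

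A single coefficient identity in Corollary~\ref{cor:GW} involves only a finite set $\mathcal H$ of values of $h^p$. Let $M$ be the image of $\KK[[h,\eps]]$ in the $\KK[[\eps]]$-valued functions on $\mathcal H$. It is a finitely generated $\KK[[\eps]]$-module. Almost all $h_k$ act on it by zero. All of them act nilpotently on $M/(\eps)M$, because their values lie in $(\eps)$. By Nakayama's lemma, the $G_{\mathbf j}$ generate $M$. So the identity holds for every $G\in\KK[[h,\eps]]$. Take for $G$ a polynomial which vanishes at all points of $\mathcal H$ but one.
\end{proof}

\begin{proposition}\label{prop:eqs}
\leavevmode
\begin{enumerate}
\item The series $e^{-z}\sum_\nu R_\nu z^{\|\nu\|}-1$ contains only negative powers of $z$.
\item For every $\lambda\in\Lambda$, the following series is symmetric in $z_1$ and $z_2$:
\[
\exp\Big(-\eps_1\sum_{j\ge1}\frac{(z_1/z_2)^j}{f_j}\Big)
\sum_{\nu+\nu'=\lambda}R_\nu(h;\eps_1,\eps_2)\,R_{\nu'}(h+\eps_1\nu;\eps_1,\eps_2-\eps_1)\,z_1^{\|\nu\|}z_2^{\|\nu'\|}.
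\]
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to prove both statements for $h=\eps_2a$, where $a\in\Lambda$ has nonnegative entries. Indeed, with finitely many $h_k$, each homogeneous part is a polynomial, and these points are Zariski dense.

On $\PP^1\times\PP^1$ take a toric fibre $F$ with fixed points $p,p'$. Let the weight along $F$ at $p$ be $\eps_1$, and let the normal weight be $\eps_2$. The sequence $\GG=(a_kF)$ is the only toric splitting of $\|a\|F$ with multiplicities $a$ along $F$. It has $h^p=\eps_2a$ and $\wt(\GG)\ne0$.

For (1), blow up $p$. Apply Corollary~\ref{cor:GW}(1) with $h^{p'}=\eps_2a$ prescribed, and divide by $\wt(\GG)$.

For (2), also blow up the point where $E_1$ meets the strict transform of $F$. This point has weights $(\eps_1,\eps_2-\eps_1)$. The strict transform of $E_1$ is now a $(-2)$-curve of class $E_1-E_2$. The tangent weights at its fixed points have sum $\eps_1$. Its reflection fixes $F$ and exchanges $E_1$ and $E_2$. Let $p''$ be the point where $E_2$ meets the strict transform of $F$. It is not on the $(-2)$-curve. The value of $h^{p''}$ for $\pi^*\GG+\nu E_1+\nu'E_2$ is $\eps_2a+\eps_1(\nu+\nu')$. So prescribing $h^{p''}$ fixes both $a$ and $\nu+\nu'$. Now apply Corollary~\ref{cor:GW}(2) with $z_i=Q^{E_i}$.
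\end{proof}

\section{Proofs for rational surfaces and the plane}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first show that the series \eqref{eq:DTseries} are those of Section~\ref{sec:series}. Put $\zeta_{-k}=h_k/\zeta_k$ and write
\[
\sum_\nu R_\nu\,\zeta^\nu z^{\|\nu\|}=\tau(z)\big(1+(\eps_1+\eps_2)g(z)\big)+O(\eps^2).
\]
By Lemma~\ref{lem:R}, $\tau$ and $g$ are power series in the $\zeta_{\pm k}$. Also $\log\tau(z)=\sum_j\ell_jz^j-\log C$, where $w_k=B_k\zeta_k$. The $\zeta_{\pm k}$ differ from the $\xi_{\pm k}$ by invertible series in $h$. Consider the Poisson bracket
\[
\{A,A'\}=\sum_{k\ge1}(\vartheta_kA\,\partial_kA'-\partial_kA\,\vartheta_kA')
=\sum_{k\ge1}\Big(\frac{\partial A}{\partial\zeta_k}\frac{\partial A'}{\partial\zeta_{-k}}-\frac{\partial A}{\partial\zeta_{-k}}\frac{\partial A'}{\partial\zeta_k}\Big).
\]
In the first expression, $\partial_k=\partial/\partial h_k$ is taken with $\zeta_1,\zeta_2,\dots$ fixed.

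In Proposition~\ref{prop:eqs}(2), take the coefficient of $\eps_1^1\eps_2^0$, multiply by $\zeta^\lambda$, and sum over $\lambda$. We find that
\[
\sum_k\vartheta_k\tau(z_1)\,\partial_k\tau(z_2)+\tau(z_1)\tau(z_2)\Big(g(z_1)-\sum_{j\ge1}\frac{(z_1/z_2)^j}{f_j}\Big)
\]
is symmetric in $z_1,z_2$. Antisymmetrize, and divide by $\tau(z_1)\tau(z_2)$. The division is allowed because the coefficient of each $\zeta$-monomial in this product is a Laurent polynomial in $z_1,z_2$. The result is
\[
\{\log\tau(z_1),\log\tau(z_2)\}=\sum_{j\ne0}\frac{(z_1/z_2)^j}{f_j}+g(z_2)-g(z_1).
\]
Therefore
\begin{equation}\label{eq:darboux}
\{\ell_i,\ell_j\}=\delta_{i+j,0}/f_i\qquad(i,j\ne0).
\end{equation}

Consider the Jacobian matrix $(\partial\ell_i/\partial\zeta_a)_{i,a\ne0}$. The coefficient of each monomial in it is supported on a single diagonal, and its constant term is diagonal and invertible. So it is an invertible power series over the ring of matrices with finite rows and columns. We can thus invert the matrix identity \eqref{eq:darboux} as in finite dimension. This gives
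\[
\sum_{j>0}f_j\,d\ell_{-j}\wedge d\ell_j=\sum_{k>0}d\zeta_{-k}\wedge d\zeta_k .
\]
By the formal Poincar\'e lemma, $\sum f_j\ell_{-j}\,d\ell_j-\sum\zeta_{-k}\,d\zeta_k=d\Psi$ for a power series $\Psi$. Contracting with $\vartheta_k$, we get
\begin{equation}\label{eq:action}
\sum_{j>0}f_j\,\ell_{-j}\,\vartheta_k\ell_j=h_k+\vartheta_k\Psi .
\end{equation}

Apply $\vartheta_l$ to \eqref{eq:action} and antisymmetrize in $k,l$. This gives \eqref{eq:iso}. By Proposition~\ref{prop:iso}, the $q_{kl}$, as functions of the $q_k$, are the periods of the curves \eqref{eq:curve}. The part of \eqref{eq:action} which is independent of $w$ is \eqref{eq:h}. By Lemma~\ref{lem:R}, the terms of order $0$ and $1$ in $\eps$ of Proposition~\ref{prop:eqs}(1) give conditions (1) and (2) of Definition~\ref{def:BCD}. So these conditions have a solution, namely \eqref{eq:DTseries}, and it is unique by Lemma~\ref{lem:BCD}.

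For toric $S$, the theorem is now Proposition~\ref{prop:limit} with $G=1$. This includes $\PP^2$.

Any smooth projective rational surface deforms to a toric one, by moving the centres of its blow-ups. The numbers $N_{\beta,n}$ are deformation invariant. On the right side of the formula, only splittings with all $v(\beta_k)\ge0$ contribute. If $v(\gamma)\ge0$, then $\gamma$ or $K_S-\gamma$ is effective by Riemann--Roch, and not both, as $p_g=0$. Both conditions are closed in families. Hence the set of effective classes with $v\ge0$ is deformation invariant, and so is the right side.
\end{proof}

\begin{proposition}\label{prop:poly}
Fix $S$, the classes $\beta_2,\beta_3,\dots$, and an integer $i$. Let $G$ be a series in $h$ whose coefficients are polynomials in $\beta_1$. Put $n=\sum_kv(\beta_k)-i$. For all $\beta_1$ with $n\ge0$, the number $\CT\,t^nU_\bb G$ equals $\prod_{k\ge2}c_{1k}^{\beta_1\beta_k}$ times a fixed polynomial in $\beta_1$. It vanishes if $i<0$.
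\end{proposition}

\begin{proof}
Write $v_k=v(\beta_k)$ and $U_\bb=\widetilde U\prod h_k^{-v_k}$. By Section~\ref{sec:series},
\[
\widetilde U(0)=\prod_kf_k^{v_k}b_k^{-K_S\beta_k}\prod_{k<l}c_{kl}^{\beta_k\beta_l},
\]
and $f_1=b_1=1$. The coefficient of a monomial of degree $i$ in $\widetilde U/\widetilde U(0)$ is a polynomial in $\beta_1$ of degree at most $2i$. Expanding $t^n$ gives
\begin{equation}\label{eq:expand}
\CT\,t^nU_\bb G=\sum_a n(n-1)\cdots(n-n_a+1)\prod_{k\ge2}\frac{k^{v_k-a_k}}{(v_k-a_k)!}\ \operatorname{Coeff}_{h^a}(\widetilde UG).
\end{equation}
Here $h^a$ runs over the monomials of degree $i$ with $a_k\le v_k$ for all $k\ge2$, and $n_a=\sum_{k\ge2}(v_k-a_k)$. No condition on $a_1$ is needed. Indeed, if $a_1>v_1$, then $0\le n<n_a$ and the term vanishes. So the range of summation is finite and independent of $\beta_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walls} and Corollary~\ref{cor:first}]
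Apply Proposition~\ref{prop:poly} on $\PP^2$, with $G=1$ and $i=\delta-\codim_\mu(d)$. This gives the polynomials $N_{\mu,i}$. In \eqref{eq:expand}, the term $h^a=h_1^i$ has degree exactly $2i+2\sum_{k\ge2}v_k$ in $d$, because the coefficient $y+4+y^{-1}$ of $h_1$ in $h_1/q_1$ is nonzero. All other terms have smaller degree. The case $i=0$ of \eqref{eq:expand} is the stated value at $\delta=\codim_\mu(d)$.

For $\mu=(1,0,\dots)$ we have $\codim_\mu(d)=2d-1$. Any other $\mu\ne0$ has $a=\|\mu\|\ge3$. Put $b=\lfloor a/2\rfloor$. Then $\sum_{k\ge2}v_k\le b(b+3)/2$, so for $d\ge a$,
\[
\codim_\mu(d)-2d\ \ge\ (a-2)d-\tfrac{a(a-3)}2-\tfrac{b(b+3)}2\ \ge\ \tfrac{a(a-1)}2-\tfrac{b(b+3)}2\ \ge\ 1 .
\]
So for $\delta\le2d-2$ only $\mu=0$ contributes, and this term must be $N_\delta(d;y)$. For $\delta=2d-1$ there is one more term. As $b_2=\frac12$ and $c_{12}=2y+5+2y^{-1}$, it equals $\binom n2(2[2])^4\,2^{-3}c_{12}^{d-2}$.
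\end{proof}

\begin{example}
We compare with the known node polynomials at $y=1$. For $d=2,3,4$ there are no reduced curves with $2d-1$ or $2d$ nodes. So Corollary~\ref{cor:first} gives
\[
N_3(2)=-32,\qquad N_5(3)=-1728,\qquad N_7(4)=-54432 .
\]
For $\delta=2d$ we need the following logarithmic derivatives at $h=0$:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccccc}
 & h_1/q_1 & h_2/q_2 & 1/q_{12} & B_1 & B_2 & C & D\\ \hline
\partial_1\log & 6 & -\frac{32}9 & -\frac{64}9 & -5 & -\frac{32}9 & -1 & 12\\
\partial_2\log & -\frac{64}9 & \frac34 & -\frac{32}9 & -\frac{16}9 & -\frac{37}8 & -\frac{17}8 & \frac32
\end{array}
\]
With $d_1=d-2\ge0$ and $v_1=d_1(d_1+3)/2$, formula \eqref{eq:expand} becomes
\[
N^{d,2d}-N_{2d}(d)=16\binom d2\,9^{d-3}\,\big(54v_1^2-199d_1v_1-197v_1-80d_1-270\big).
\]
Hence $N_4(2)=480$, $N_6(3)=44448$ and $N_8(4)=1775520$. All six values agree with the polynomials of Kleiman and Piene \cite{KP}.
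\end{example}

\section{Relative invariants, Hirzebruch surfaces and $\PP(1,1,m)$}\label{sec:rel}

We return to the notation of Section~\ref{sec:caps}. Let $p'$ be the second fixed point of $E$. Its weights are $(-\eps_1,\eps_2+m\eps_1)$. We have $[p']=[p]-\eps_1$ on $E$, and $h^{p'}=h^p-\eps_1\iota$. Our aim is to invert Lemma~\ref{lem:cap}. We do so by blowing up $p$ and $p'$ repeatedly.

\begin{lemma}\label{lem:vertex}
There are nonzero $\eta_k\in\CC((u))$, for $k\ne0$, with $\eta_1=1$ and the following property. Let $\widehat Y_n$ be the series of the blow-up of $S$ at $p$, relative to the strict transform of $E$, and put $z=Q^{E_1}$. Then $\widehat Y_n(P)=Y_n(\mathcal VP)$, where
\[
\mathcal VP=\exp\Big(\sum_{k\ge1}\eta_{-k}\sfa_kz^{-k}\Big)\,P\big(\sfa_k+\eps_1\eta_kz^k,\ \sfb_k+\eta_kz^k\big).
\]
For the blow-up at $p'$, the same holds with
\[
\mathcal V'P=\exp\Big(\sum_{k\ge1}\eta_{-k}(\sfa_k-\eps_1\sfb_k)z^{-k}\Big)\,P\big(\sfa_k,\ \sfb_k+\eta_kz^k\big).
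\]
\end{lemma}

\begin{proof}
Degenerate the blow-up to $S\cup\widehat\Sigma$, where $\widehat\Sigma$ is the ruled surface of Lemma~\ref{lem:cap} blown up at $p\in E$. Consider connected maps to $\widehat\Sigma\times\CC$, relative to both sections, with $\ell$ contacts and degree $b$ over $E$. The logarithmic anticanonical class of $\widehat\Sigma$ is $2F$. So $s$ times the virtual class pushes forward to a class of dimension $2b+\ell-1$ on $E^\ell$, polynomial in $\eps$ and $s$. It vanishes if $b>0$. If $b=0$, it comes from the diagonal $E\subset E^\ell$, so it vanishes unless $\ell\le2$.

For $\ell=2$ it is a constant multiple of $[E]$, which can be computed over $E\setminus\{p\}$. There it agrees with the class for $\Sigma$, which passes a contact condition on unchanged.

For $\ell=1$ the curve class is $kE_1$ or $k(F-E_1)$, and we get a constant multiple of $[p]$. The multiple is nonzero, as its genus zero term is $(-1)^{k-1}/k^2$ by \cite{BP}. A component of class $kE_1$ absorbs a contact of order $k$ and restricts its insertion to $p$. A component of class $k(F-E_1)$ creates a contact of order $k$ with insertion $[p]$. This gives $\mathcal V$, and in the same way $\mathcal V'$.

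Finally, Lemma~\ref{lem:cap} for the strict transform of $E$ gives $\cZ_{E_1,0}=\eta_1$. The same lemma for $E_1$ gives $\cZ_{E_1,0}=1$.
\end{proof}

In the next statement, $P$ prescribes finitely many contacts of any kind. The factor $e^{\sfb_1}$ makes all remaining contacts simple and unspecified.

\begin{theorem}\label{thm:rel}
Let $m\in\ZZ$ and $P\in\CC((u))[\sfa,\sfb]$. There are series $G_j\in\CC((u))[\iota][[h]]$, $j\ge0$, such that for every smooth projective toric $S$, every toric curve $E$ with $E^2=-m$, and all $\beta$ and $n$,
\[
Y_{\beta,n}(e^{\sfb_1}P)\big|_{\eps=0}=\sum_{j\ge0}\ \sum_{\bb\vdash\beta-jE}\CT\,t^n\,U_\bb\,G_j\big|_{\iota_k=\beta_kE}.
\]
For $P=1$ we can take $G_0=1$.
\end{theorem}

\begin{proof}
Call a pair $(G,A)\in\KK[\iota][[h,\eps]]\times\cP[[x]]$ \emph{$m$-admissible} if, for all such $(S,E)$ and all $n$, the $\cZ_{\beta,n}[G]$ lie in $\QQ(y)[\eps]$ and
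\[
\sum_\beta\cZ_{\beta,n}[G]\,Q^\beta=Y_n(e^{\sfb_1}A).
\]
By Lemma~\ref{lem:cap}, the pair $(1,P_m)$ is $m$-admissible.

Let $(G,A)$ be $(m+1)$-admissible, and let $i\ge1$. Apply the definition to the blow-up of $S$ at $p$, multiply by $e^{-z}$, and take the coefficient of $z^{-i}$. Use Section~\ref{sec:blowup} on the left and Lemma~\ref{lem:vertex} on the right. We see that the coefficients of $z^{-i}$ in
\[
e^{-z}\sum_\nu z^{\|\nu\|}R_\nu(h;\eps_1,\eps_2)\,G(h+\eps_1\nu,\iota+\nu;\eps_1,\eps_2-\eps_1)
\quad\text{and}\quad
\mathcal VA\big|_{x\mapsto x/z,\ \eps_2\mapsto\eps_2-\eps_1}
\]
form an $m$-admissible pair. The blow-up at $p'$ gives a second one, from
\[
e^{-z}\sum_\nu z^{\|\nu\|}R_\nu(h-\eps_1\iota;-\eps_1,\eps_2+m\eps_1)\,G(h,\iota+\nu;\eps_1,\eps_2)
\quad\text{and}\quad
\mathcal V'A\big|_{x\mapsto x/z}.
\]
The two pairs are congruent modulo $\eps_1$. So their difference, divided by $\eps_1$, is again $m$-admissible. Call the first pair $\mathcal A_i(G,A)$ and the divided difference $\mathcal B_i(G,A)$. Applying words of length $N$ in these operations to $(1,P_{m+N})$, we obtain a family of $m$-admissible pairs $(G_\omega,A_\omega)$.

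We claim that the $A_\omega|_{x=\eps=0}$ span $\CC((u))[\sfa,\sfb]$. At $x=0$ the $A_\omega$ do not depend on $\eps_2$. Put $\mathcal X=\exp\sum\eta_{-k}\sfa_kz^{-k}$. At $x=\eps=0$, the operations $\mathcal A_i$ and $\mathcal B_i$ send $A$ to the coefficients of $z^{-i}$ in
\[
\mathcal X\,A(\sfa,\sfb_l+\eta_lz^l)\qquad\text{and}\qquad
\mathcal X\sum_{k\ge1}\Big(\eta_{-k}\sfb_kz^{-k}+\eta_kz^k\frac{\partial}{\partial\sfa_k}\Big)A(\sfa,\sfb_l+\eta_lz^l).
\]
On the part of highest degree in $\sfb$, they act as multiplication by the coefficients of $z^{-i}$ in $\mathcal X$ and in $\mathcal X\sum\eta_{-k}\sfb_kz^{-k}$. These coefficients are $\eta_{-i}\sfa_i$ and $\eta_{-i}\sfb_i$, plus polynomials in variables of smaller index. So they generate the polynomial ring. The claim follows by induction on the degree in $\sfb$.

Now set $\eps=0$. By Proposition~\ref{prop:limit}, $\cZ_{\beta,n}[G_\omega]$ is a finite $\QQ(y)$-linear combination of coefficients of $G_\omega$, and its value lies in $\QQ(y)$. Applying a $\QQ(y)$-linear retraction $\KK\to\QQ(y)$ to these coefficients, we may assume that $G_\omega$ is defined over $\QQ(y)\subset\CC((u))$. By the claim, we can write $P=\sum_jx^j\sum_\omega\gamma_{j,\omega}A_\omega$, one power of $x$ at a time, with finite inner sums. Put $G_j=\sum_\omega\gamma_{j,\omega}G_\omega$. For $P=1$ we use only the empty word when $j=0$.
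\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hirz}]
The proof of Lemma~\ref{lem:cap} applies to the section $H\subset\Sigma_m$ also in the presence of the disjoint relative divisor $E$. Since $H^2\ge0$, imposing simple unspecified contacts along $H$ does not change the invariants. So by Theorem~\ref{thm:Bo},
\[
N^{(\Sigma_m,\beta),\delta}(y)=Y_{\beta,n}(e^{\sfb_1})\big|_{\eps=0}.
\]
Apply Theorem~\ref{thm:rel} with $P=1$. The left side and the $U_\bb$ are defined over $\QQ(y)$. We may therefore apply a $\QQ(y)$-linear retraction $\CC((u))\to\QQ(y)$ to the coefficients of the $G_j$. Finally, for $m\ge1$ the pairs $(\Sigma_m,dH)$ and $(\PP(1,1,m),dH)$ have the same lattice polygon, and hence the same refined Severi degrees.
\end{proof}

\end{document}
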